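\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ta}{\widetilde{\alpha}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\MHM}{\mathrm{MHM}}
\newcommand{\dv}{\mathrm{div}}
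\numberwithin{equation}{section}

\title{Monotonicity of minimal exponents in the MMP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the minimal exponent of a function from smooth varieties to klt pairs, and prove that it never decreases in the MMP. In particular, in every dimension, a relative MMP preserves higher Du Bois and higher rational singularities of the fibers at all smooth points of the total space.
\end{abstract}

\maketitle

\emph{All varieties in this paper are defined over $\bC$.}

\section{Introduction}

Proofs of termination for the minimal model program (MMP) typically rest on invariants that improve at each step. Using difficulties and log canonical thresholds, Han, Liu and Zhuang proved effective termination of general type MMPs in dimension at most five \cite{HLZ25}. Hashizume has since extended this to all dimensions \cite{Has26}. Without bigness, and for rational boundaries, termination has been obtained for log canonical fourfolds \cite{OAI26} and for the klt MMP with K\"ahler scaling \cite{HW26}. The general conjecture is open.

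The log canonical threshold is monotone in the MMP because it is computed from discrepancies. However, it stops at $1$, so it cannot distinguish a smooth fiber of a family from a fiber with log canonical singularities. On a smooth variety, the invariant that continues past $1$ is Saito's minimal exponent $\ta$. It is infinite exactly for smooth hypersurfaces. A reduced hypersurface is $k$-Du Bois if and only if $\ta\ge k+1$ \cite{MOPW23,JKSY22}, and $k$-rational if and only if $\ta>k+1$ \cite{FL24,MP22}. The minimal exponent is defined by $\cD$-modules, so the negativity lemma alone does not control it. Moreover, the varieties in an MMP are usually singular.

Our first result says that the minimal exponent is monotone nevertheless.

\begin{thm}[see Corollary \ref{cor:curve}]\label{main:smooth}
Let $X\to T$ be a projective surjective morphism from a smooth variety to a smooth curve, and let $X\dashrightarrow Y$ be a finite sequence of steps of a $K_X$-MMP over $T$. Then for every $t\in T$ and every smooth point $y$ of $Y$ lying over $t$,
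\[
\ta_y(Y_t)\ge \min_{x\in X_t}\ta_x(X_t).
\]
In particular, if $X_t$ is $k$-Du Bois, $k$-rational, or smooth, then so is $Y_t$ at $y$.
\end{thm}

There is no restriction on the dimension, on the choice of extremal rays, or on the singularities of the intermediate models. Theorem \ref{main:smooth} follows from the existence of an invariant which makes sense on all of these models.

\begin{thm}[see Theorem \ref{thm:monotone} and Proposition \ref{prop:comparison}]\label{main:klt}
To every klt pair $(X,\Delta)$ and every nonconstant regular function $f$ on $X$ one can attach a number $\ta(X,\Delta;f)\in(0,+\infty]$ with the following properties.
\begin{enumerate}
\item If $X$ is smooth, then $\ta(X,0;f)$ is the minimal exponent of $f$.
\item $\min\{1,\ta(X,\Delta;f)\}=\min\{1,\lct(X,\Delta;\dv f)\}$.
\item $\ta(X,\Delta;f)$ does not decrease under any birational step of a $(K_X+\Delta)$-MMP.
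\item $\ta(X,\Delta;f)$ is unchanged by flops and by finite crepant covers.
\end{enumerate}
\end{thm}

As applications, we show that smooth minimal models maximize the minimal exponent of each fiber (Corollary \ref{cor:minimal}), and that every model in the MMP of a log smooth family is locally a product along its quotient singularities (Corollary \ref{cor:product}). We also bound from below the codimension of the standard flips that can occur inside a fiber (Corollary \ref{cor:flip}).

We stress that these results prove no new case of termination. The invariant need not increase strictly under a flip (Example \ref{ex:flip}).

\medskip

\noindent\textbf{Sketch of proof.} On a smooth variety $W$, the inequality $\ta(f)\ge\gamma$ is equivalent to the vanishing of a morphism $\theta^\gamma_W\colon\omega_W\to Q^\gamma_W$ in the derived category of $\cO_W$-modules. Here $Q^\gamma_W$ is a graded de Rham complex built from the $V$-filtration. Because $\theta^\gamma_W$ is $\cO_W$-linear, its vanishing can be transported by adjunction. For a resolution $p\colon W\to X$ of a smooth variety, it turns out that $\theta^\gamma_X=0$ if and only if $\theta^\gamma_W$ vanishes on the subsheaf $p^*\omega_X\subseteq\omega_W$. Thus the model $X$ enters only through this subsheaf. An analogous subsheaf exists for every klt pair, and it shrinks along the MMP.

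The complexes we use, and their behavior under birational morphisms, appear in the work of Schnell and Yang \cite{SY23} and of Chen and Musta\c{t}\u{a} \cite{CM25}. The latter describes the minimal exponent on a smooth variety through a log resolution, and is the closest earlier work we know of. Descending a property of singularities along a split morphism is an idea familiar from \cite{Kov00}. The comparison of models by their canonical divisors follows \cite{Kaw02}.

\medskip

\noindent\textbf{Outline of the article.} Section \ref{sec:prelim} recalls the facts we need about Hodge modules and constructs $\theta^\gamma_W$. Theorem \ref{main:klt} is proved in Section \ref{sec:invariant}. Section \ref{sec:app} contains the proof of Theorem \ref{main:smooth}, the applications, and two examples.

\section{Preliminary}\label{sec:prelim}

\subsection{Notation and conventions}

Varieties are irreducible and quasi-projective. Boundaries have real coefficients, and our terminology for pairs and for the MMP is that of \cite{KM98}. We write $A_{X,\Delta}(E)$ for the log discrepancy of a divisor $E$ over $X$. A function and its pullbacks are denoted by the same letter.

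An \emph{alteration} of $X$ is a projective, surjective, generically finite morphism $\mu\colon W\to X$ with $W$ smooth. If $K_X+\Delta$ is $\bR$-Cartier, we define $\Delta_W$ by
\[
K_W+\Delta_W=\mu^*(K_X+\Delta),
\]
where $K_X$ and $K_W$ are the divisors of one rational top form on $X$ and of its pullback. We use the same notation when $\mu$ is only dominant and generically finite. By \cite[Proposition 5.20]{KM98}, applied to the Stein factorization of an alteration, the sub-pair $(W,\Delta_W)$ is klt (resp.\ log canonical) whenever $(X,\Delta)$ is.

\subsection{Minimal exponents}

Let $W$ be a smooth variety of dimension $n$ and $f$ a nonconstant regular function on $W$. If $f(x)=0$, the \emph{minimal exponent} $\ta_x(f)$ is the negative of the largest root of $b_{f,x}(s)/(s+1)$, where $b_{f,x}$ is the local Bernstein--Sato polynomial. By convention $\ta_x(f)=+\infty$ if $f(x)\neq0$ or $df(x)\ne0$. This number depends only on $\dv f$. We put $\ta(f):=\min_{x\in W}\ta_x(f)$.

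Let $M$ be a mixed Hodge module on $W$ with underlying filtered left $\cD_W$-module $(\cM,F)$. Its direct image under the graph embedding $W\to W\times\bA^1_t$ of $f$ is
\[
B(M)=\bigoplus_{j\ge0}\cM\,\partial_t^j\delta,\qquad F_kB(M)=\bigoplus_{j\ge0}F_{k-j}\cM\,\partial_t^j\delta .
\]
A vector field $\xi$ on $W$ acts by
\[
\xi(m\,\partial_t^j\delta)=\xi(m)\,\partial_t^j\delta-\xi(f)\,m\,\partial_t^{j+1}\delta .
\]
Let $V^\bullet B(M)$ be the Kashiwara--Malgrange filtration along $t=0$, indexed so that $\partial_tt-\alpha$ is nilpotent on $\gr_V^\alpha$. Each $V^\alpha B(M)$ is a $\cD_W$-submodule.

We write every positive rational number as
\[
\gamma=k+\alpha,\qquad k\in\mathbb Z_{\ge0},\quad \alpha\in(0,1].
\]
Let $M_W:=\bQ^H_W[n]$, whose underlying module is $\cO_W$ with $\gr^F_0\cO_W=\cO_W$. Define the ideal $I^\gamma(f)\subseteq\cO_W$ by
\[
\gr^F_kV^\alpha B(M_W)=I^\gamma(f)\cdot\partial_t^k\delta\subseteq \gr^F_kB(M_W)=\cO_W\cdot\partial_t^k\delta .
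\]
These are Saito's microlocal multiplier ideals. We need two of their properties.

\begin{thm}\label{thm:ideals}
In the above notation:
\begin{enumerate}
\item \textup{(\cite{Sai16}, see also \cite[Section 6]{MP20})} The ideal $I^\gamma(f)$ is trivial at $x$ if and only if $\gamma\le\ta_x(f)$.
\item \textup{(\cite{BS05})} If $\gamma\le1$, then $I^\gamma(f)$ is the multiplier ideal of $(\gamma-\varepsilon)\,\dv f$ for $0<\varepsilon\ll1$. Equivalently, a local function $h$ lies in $I^\gamma(f)$ if and only if
\[
A_{W,0}(E)+\ord_Eh\ge\gamma\cdot\ord_Ef
\]
for every divisor $E$ over its domain.
\end{enumerate}
\end{thm}

\subsection{Graded de Rham complexes}

For a filtered left $\cD_W$-module $N$, consider the complex of $\cO_W$-modules
\[
C_k(N):=\Big[\gr^F_{k-n}N\to\Omega^1_W\otimes\gr^F_{k-n+1}N\to\cdots\to\omega_W\otimes\gr^F_kN\Big],
\]
placed in degrees $-n,\dots,0$. For a mixed Hodge module $M$ on $W$ and $\gamma=k+\alpha$, set
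\[
G(M):=C_0\big(B(M)\big),\qquad Q^\gamma(M):=C_k\big(B(M)/V^\alpha B(M)\big).
\]
The operator $\partial_t^k$ is $\cD_W$-linear and raises $F$ by $k$. Followed by the quotient map, it gives a morphism of complexes
\[
\theta^\gamma(M)\colon G(M)\to Q^\gamma(M),
\]
which is natural in $M$. Morphisms of mixed Hodge modules are bistrict for $F$ and $V$, so $G$ and $Q^\gamma$ are exact. They therefore extend, together with $\theta^\gamma$, to functors from $D^b\MHM(W)$ to the derived category $D(\cO_W)$.

We use Saito's direct image theorem in the following form.

\begin{thm}\label{thm:direct image}
Let $\nu\colon W'\to W$ be an alteration of a smooth variety, and let $M\in D^b\MHM(W')$. Then there are isomorphisms
\[
G(\nu_*M)\cong R\nu_*G(M),\qquad Q^\gamma(\nu_*M)\cong R\nu_*Q^\gamma(M),
\]
under which $\theta^\gamma(\nu_*M)$ corresponds to $R\nu_*\theta^\gamma(M)$.
\end{thm}

\begin{proof}
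For a mixed Hodge module $M$, the direct image of $(B(M);F,V)$ is bistrict, and its cohomology modules are the $(B(\cH^i\nu_*M);F,V)$; see \cite[Proposition 3.3.17]{Sai88} and \cite[Theorem 2.14]{Sai90}. The functor $\nu_*$ on derived categories is computed by complexes of modules that are acyclic for it \cite[Theorem 4.3]{Sai90}. Applying the first statement term by term, we see that $B(\nu_*M)$ is bifiltered quasi-isomorphic to the direct image of $B(M)$. This identification is compatible with $\partial_t$, as the morphism is the identity on $\bA^1$.

Finally, graded de Rham complexes commute with proper direct images of filtered $\cD$-modules \cite[2.3.7]{Sai88}. No shift of $F$ occurs, since $\dim W'=\dim W$.
\end{proof}

For $M=M_W$ we have $G(M_W)=\omega_W$. We denote the resulting morphism in $D(\cO_W)$ by
\[
\theta^\gamma_W\colon\omega_W\to Q^\gamma_W .
\]
Its formation commutes with restriction to open subsets.

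\section{Minimal exponents of klt pairs}\label{sec:invariant}

In this section we construct the invariant of Theorem \ref{main:klt} and establish its properties.

\subsection{Two lemmas}

We begin by recovering the minimal exponent from $\theta^\gamma_W$.

\begin{lem}\label{lem:criterion}
Let $f$ be a nonconstant regular function on a smooth variety $W$. Then $\theta^\gamma_W=0$ if and only if $\gamma\le\ta(f)$.
\end{lem}

\begin{proof}
The degree $0$ term of $Q^\gamma_W$ is $\omega_W\otimes\cO_W/I^\gamma(f)$, and $\theta^\gamma_W$ is represented by the quotient map onto this term. If $\gamma\le\ta(f)$, the term is zero by Theorem \ref{thm:ideals}(1). Hence $\theta^\gamma_W=0$.

Now suppose that $\gamma>\ta_x(f)$ for some $x\in W$. Then $I^\gamma(f)\subseteq\mathfrak m_x$. Since $\ta_x(f)$ is finite, we also have $df(x)=0$. If $k=0$, the degree $-1$ term of $Q^\gamma_W$ is zero. If $k\ge1$, it is a quotient of $\Omega^{n-1}_W$, and the differential is induced by $-df\wedge$. In both cases $\cH^0(Q^\gamma_W)$ surjects onto $\omega_W\otimes\cO_W/\mathfrak m_x$. Thus $\cH^0(\theta^\gamma_W)$ is a surjection onto a nonzero sheaf, and $\theta^\gamma_W\neq0$.
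\end{proof}

Given an invertible subsheaf $\cL\subseteq\omega_W$, we write $\theta^\gamma_W|_{\cL}$ for the composition $\cL\to\omega_W\to Q^\gamma_W$ in $D(\cO_W)$. The next lemma is the main step.

\begin{lem}\label{lem:transport}
Let $\nu\colon W'\to W$ be an alteration of a smooth variety, and let $\cL\subseteq\omega_W$ be an invertible subsheaf. Regard $\nu^*\cL$ as a subsheaf of $\omega_{W'}$ by pulling back forms. Then
\[
\theta^\gamma_W|_{\cL}=0\quad\Longleftrightarrow\quad\theta^\gamma_{W'}|_{\nu^*\cL}=0 .
\]
\end{lem}

\begin{proof}
Let $u\colon M_W\to\nu_*M_{W'}$ be the adjunction morphism. Both varieties are smooth of the same dimension, so duality gives a trace morphism $\nu_*M_{W'}\to M_W$. Its composition with $u$ is multiplication by $\deg\nu$. Hence $u$ has a left inverse.

By Theorem \ref{thm:direct image} and the naturality of $\theta^\gamma$, we obtain a commutative diagram in $D(\cO_W)$
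\[
\begin{tikzcd}[column sep=large]
\cL\arrow[r,"j"] & \omega_W\arrow[r,"\theta^\gamma_W"]\arrow[d,"G(u)"'] & Q^\gamma_W\arrow[d,"Q^\gamma(u)"]\\
& R\nu_*\omega_{W'}\arrow[r,"R\nu_*\theta^\gamma_{W'}"] & R\nu_*Q^\gamma_{W'}
\end{tikzcd}
\]
where $j$ is the inclusion. The morphism $Q^\gamma(u)$ has a left inverse. So $\theta^\gamma_W|_{\cL}$ vanishes if and only if the morphism
\begin{equation}\label{eq:composite}
R\nu_*\theta^\gamma_{W'}\circ G(u)\circ j\colon\ \cL\to R\nu_*Q^\gamma_{W'}
\end{equation}
vanishes.

By Grauert--Riemenschneider vanishing, $R\nu_*\omega_{W'}=\nu_*\omega_{W'}$, which is a torsion free sheaf. Over the dense open subset of $W$ where $\nu$ is finite and \'etale, $G(u)$ is the pullback of forms. Hence it is the pullback of forms everywhere. It follows that under the adjunction
\[
\mathrm{Hom}_{D(\cO_W)}(\cL,R\nu_*Q^\gamma_{W'})\cong\mathrm{Hom}_{D(\cO_{W'})}(\nu^*\cL,Q^\gamma_{W'}),
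\]
the morphism \eqref{eq:composite} corresponds to $\theta^\gamma_{W'}|_{\nu^*\cL}$. This proves the lemma.
\end{proof}

\subsection{Definition and monotonicity}

Let $(X,\Delta)$ be a klt pair and $W\to X$ an alteration. Since $\lfloor\Delta_W\rfloor\le0$, we have an invertible subsheaf
\[
\cL_W(X,\Delta):=\omega_W(\lfloor\Delta_W\rfloor)\subseteq\omega_W .
\]
If $\nu\colon W'\to W$ is a further alteration, then $\Delta_{W'}\ge\nu^*\lfloor\Delta_W\rfloor-K_{W'/W}$. The right hand side has integer coefficients, so
\begin{equation}\label{eq:pullback}
\nu^*\cL_W(X,\Delta)\subseteq\cL_{W'}(X,\Delta).
\end{equation}

\begin{defn}
Let $(X,\Delta)$ be a klt pair and $f$ a nonconstant regular function on $X$. A positive rational number $\gamma$ is \emph{admissible} for $(X,\Delta;f)$ if
\[
\theta^\gamma_W|_{\cL_W(X,\Delta)}=0
\]
for every alteration $W\to X$. The \emph{minimal exponent} $\ta(X,\Delta;f)$ is the supremum of the real numbers $c\ge0$ such that every rational number in $(0,c]$ is admissible.
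\end{defn}

We prove monotonicity in a form that covers birational maps and finite covers at once.

\begin{thm}\label{thm:monotone}
Let $(X,\Delta)$ and $(Y,\Gamma)$ be klt pairs, and let $Z\to X$ and $Z\to Y$ be alterations such that $\Delta_Z\ge\Gamma_Z$. Let $f$ be a nonconstant function on $Z$ that is the pullback of a regular function on $X$, and also of one on $Y$. Then
\[
\ta(X,\Delta;f)\le\ta(Y,\Gamma;f).
\]
\end{thm}

\begin{proof}
Let $\gamma$ be admissible for $(X,\Delta;f)$, and let $W\to Y$ be any alteration. Choose an irreducible component of $W\times_YZ$ that dominates $Y$, and let $W'$ be a projective resolution of it. Then $\nu\colon W'\to W$ and $W'\to Z\to X$ are alterations. The divisor $\Delta_{W'}-\Gamma_{W'}$ is the pullback of $\Delta_Z-\Gamma_Z$, hence effective. Together with \eqref{eq:pullback}, this gives
\[
\nu^*\cL_W(Y,\Gamma)\subseteq\cL_{W'}(Y,\Gamma)\subseteq\cL_{W'}(X,\Delta).
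\]
By assumption $\theta^\gamma_{W'}$ vanishes on the largest of these sheaves, so it vanishes on the smallest. By Lemma \ref{lem:transport}, $\theta^\gamma_W$ vanishes on $\cL_W(Y,\Gamma)$. As $W$ was arbitrary, $\gamma$ is admissible for $(Y,\Gamma;f)$.
\end{proof}

\subsection{Comparison with the classical invariants}

\begin{prop}\label{prop:comparison}
Let $(X,\Delta)$ be a klt pair and $f$ a nonconstant regular function on $X$.
\begin{enumerate}
\item If $X$ is smooth, then $\ta(X,0;f)=\ta(f)$.
\item A rational number $\gamma\in(0,1]$ is admissible if and only if $(X,\Delta+\gamma\,\dv f)$ is log canonical.
\item Let $g\colon U\to X$ be a dominant, generically finite morphism from a smooth variety such that $\Delta_U\ge0$. Then $\ta(f\circ g)\ge\ta(X,\Delta;f)$.
\item Assume that $X$ is smooth, that $\dv f$ is reduced and smooth and shares no component with $\Delta$, and that $\Supp(\Delta)+\dv f$ has simple normal crossings. Then $\ta(X,\Delta;f)=+\infty$.
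\end{enumerate}
\end{prop}

\begin{proof}
(1) For every alteration $\mu\colon W\to X$ we have $\cL_W(X,0)=\mu^*\omega_X$. By Lemma \ref{lem:transport}, $\gamma$ is admissible if and only if $\theta^\gamma_X=0$. Now apply Lemma \ref{lem:criterion}.

(2) For $\gamma\le1$, the complex $Q^\gamma_W$ is the sheaf $\omega_W\otimes\cO_W/I^\gamma(f)$. So $\gamma$ is admissible if and only if $\cO_W(\lfloor\Delta_W\rfloor)\subseteq I^\gamma(f)$ for all alterations $W$. By Theorem \ref{thm:ideals}(2), this means that
\begin{equation}\label{eq:lct}
A_{W,0}(E')-\ord_{E'}\lfloor\Delta_W\rfloor\ge\gamma\cdot\ord_{E'}f
\end{equation}
for all $W$ and all divisors $E'$ over $W$. If $(X,\Delta+\gamma\,\dv f)$ is log canonical, then so is $(W,\Delta_W+\gamma\,\dv f)$, and \eqref{eq:lct} follows from $\lfloor\Delta_W\rfloor\le\Delta_W$.

Conversely, assume \eqref{eq:lct}. Let $E$ be a divisor over $X$ and $e$ a positive integer. By adjoining an $e$-th root of a uniformizer of $E$, we find an alteration $W$ containing a prime divisor $E'$ that lies over $E$ with ramification index $e$. Then $\mult_{E'}\Delta_W=1-eA_{X,\Delta}(E)$, and \eqref{eq:lct} reads
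\[
\lceil eA_{X,\Delta}(E)\rceil\ge\gamma e\cdot\ord_Ef .
\]
Dividing by $e$ and letting $e\to\infty$, we get $A_{X,\Delta}(E)\ge\gamma\cdot\ord_Ef$.

(3) Take a projective compactification of $U$ over $X$ and resolve it away from $U$. This realizes $U$ as an open subset of an alteration $W\to X$. The coefficients of $\Delta_U$ lie in $[0,1)$, so $\cL_W(X,\Delta)|_U=\omega_U$. Hence $\theta^\gamma_U=0$ for every admissible $\gamma$, and we conclude by Lemma \ref{lem:criterion}.

(4) Choose $m$ such that all coefficients of $\Delta$ are at most $1-\frac1m$. By Kawamata's covering lemma \cite[Proposition 4.1.12]{Laz04}, there is a finite surjective morphism $X'\to X$ from a smooth variety with ramification index $m$ over each component of $\Delta$, such that the pullback of $\dv f$ is reduced and smooth. Then $\Delta_{X'}\le0$. Theorem \ref{thm:monotone} with $Z=X'$, together with (1), gives
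\[
\ta(X,\Delta;f)\ge\ta(X',0;f)=+\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:klt}]
Statements (1) and (2), and the positivity of the invariant, follow from Proposition \ref{prop:comparison}.

Let $(X,\Delta)\dashrightarrow(Y,\Gamma)$ be a divisorial contraction or a flip, and let $Z$ be a common projective resolution. The function $f$ is regular on $Z$, hence on the normal variety $Y$. By \cite[Lemma 3.38]{KM98} we have $\Delta_Z\ge\Gamma_Z$, so (3) follows from Theorem \ref{thm:monotone}. For a flop or a finite crepant cover, we have $\Delta_Z=\Gamma_Z$ on a common alteration. Applying Theorem \ref{thm:monotone} in both directions gives (4).
\end{proof}

\section{Applications to the relative MMP}\label{sec:app}

\subsection{Singularities of fibers}

For a morphism $X\to T$ from a smooth variety onto a smooth curve, we write $\ta(X_t):=\min_{x\in X_t}\ta_x(X_t)$.

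\begin{cor}\label{cor:curve}
In the setting of Theorem \ref{main:smooth}, we have $\ta_y(Y_t)\ge\ta(X_t)$.
\end{cor}

\begin{proof}
After shrinking $T$, choose a regular function $f$ on $T$ whose divisor is the point $t$. Let $U$ be the smooth locus of $Y$. Theorem \ref{main:klt} and Proposition \ref{prop:comparison}(3) give
\[
\ta(X_t)=\ta(X,0;f)\le\ta(Y,0;f)\le\ta(f|_U)\le\ta_y(Y_t).\qedhere
\]
\end{proof}

The last sentence of Theorem \ref{main:smooth} now follows from the criteria recalled in the introduction. The next statement does not require running an MMP.

\begin{cor}\label{cor:minimal}
Let $X$ and $Y$ be smooth varieties that are projective and surjective over a smooth curve $T$, and birational over $T$. If $K_Y$ is nef over $T$, then $\ta(Y_t)\ge\ta(X_t)$ for every $t\in T$. Equality holds if $K_X$ is also nef over $T$.
\end{cor}

\begin{proof}
Let $p\colon Z\to X$ and $q\colon Z\to Y$ be a common projective resolution, and let
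\[
E:=p^*K_X-q^*K_Y=K_{Z/Y}-K_{Z/X}.
\]
Then $-E$ is $p$-nef and $p_*E\ge0$. By the negativity lemma \cite[Lemma 3.39]{KM98}, $E\ge0$. The inequality follows from Theorem \ref{thm:monotone} and Proposition \ref{prop:comparison}(1), applied to a local equation of $t$. The last assertion follows by symmetry.
\end{proof}

\begin{cor}\label{cor:product}
Let $X\to T$ be a projective surjective morphism of smooth varieties, and let $(X,\Delta)$ be a klt pair that is log smooth over $T$. Let $(X,\Delta)\dashrightarrow(Y,\Gamma)$ be a finite sequence of steps of a $(K_X+\Delta)$-MMP over $T$. If $y\in Y$ is a smooth point or a quotient singularity lying over $t\in T$, then there is an isomorphism of analytic germs over $T$
\[
(Y,y)\cong(Y_t,y)\times(T,t).
\]
\end{cor}

\begin{proof}
An \'etale neighborhood of $y$ has the form $U/H$. Here $U$ is smooth, and $H$ is a finite group acting freely in codimension one and fixing a point $x$ over $y$. Since $U\to Y$ is \'etale in codimension one, we have $\Gamma_U\ge0$.

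Let $f$ be any function on a neighborhood of $t$ with $f(t)=0$ and $df(t)\ne0$. After shrinking $T$, Proposition \ref{prop:comparison}(4) gives $\ta(X,\Delta;f)=+\infty$. By Theorem \ref{main:klt}(3) and Proposition \ref{prop:comparison}(3), the pullback of $f$ to $U$ has infinite minimal exponent. Its differential at $x$ is therefore nonzero. As $f$ was arbitrary, $U\to T$ is smooth at $x$.

Local coordinates on $T$ are $H$-invariant functions on $U$. By averaging, we can complete them to local coordinates at $x$ such that $H$ acts linearly on the remaining ones. Taking the quotient by $H$ gives the product decomposition.
\end{proof}

\subsection{Flips inside a fiber}

The minimal exponent of the initial fiber also restricts the flips that can occur at any later stage. Recall that a \emph{standard flip of type $(a,b)$}, where $a>b\ge2$, has a flipping locus with a connected component $F\cong\bP^{a-1}$ that lies in the smooth locus and has normal bundle $\cO(-1)^{\oplus b}$.

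\begin{cor}\label{cor:flip}
Let $X\to T$ be as in Theorem \ref{main:smooth}. If some step of a $K_X$-MMP over $T$ is a standard flip of type $(a,b)$ with $F$ lying over $t\in T$, then $b\ge\ta(X_t)$.
\end{cor}

\begin{proof}
Let $Y$ be the model containing $F$, and let $f$ be a local equation of $t$. Since $f$ vanishes on $F$, its differential defines a section of the conormal bundle $\cO(1)^{\oplus b}$. As $b\le a-1$, this section vanishes at some point $y\in F$. If $y_1,\dots,y_b$ are local equations of $F$ at $y$, we can thus write $f=\sum_{i=1}^bg_iy_i$ with $g_i(y)=0$ for all $i$.

Each nonzero product $g_iy_i$ defines a hypersurface that is not normal at $y$, so $\ta_y(g_iy_i)\le1$. The minimal exponent is subadditive in the function \cite[Section 6]{MP20}, hence $\ta_y(f)\le b$. We conclude by Corollary \ref{cor:curve}.
\end{proof}

\subsection{Examples}

The first example shows that the inequality in Theorem \ref{main:klt}(3) can be an equality or strict, and that the log canonical threshold does not see the difference.

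\begin{expl}\label{ex:flip}
Let $a>b\ge2$. Let $\bC^*$ act on $\bA^{a+b}$ with weight $1$ on $x_1,\dots,x_a$ and weight $-1$ on $y_1,\dots,y_b$. The quotients $X=\{x\ne0\}/\bC^*$ and $X^+=\{y\neq0\}/\bC^*$ are the two sides of a standard flip. For $1\le r\le b$, let $f_r=\sum_{i=1}^rx_iy_i$.

In a chart $x_j=1$ or $y_j=1$, the function $f_r$ is smooth if $j\le r$. If $j>r$, it is a quadratic form of rank $2r$, whose minimal exponent is $r$. Therefore
\[
\ta(X,0;f_r)=r,\qquad
\ta(X^+,0;f_r)=\begin{cases} r, & \text{if } r<b,\\ +\infty, & \text{if } r=b.\end{cases}
\]
All the log canonical thresholds equal $1$. The case $r=b$ also shows that the bound $\ta_y(f)\le b$ in the proof of Corollary \ref{cor:flip} is attained.
\end{expl}

The second example shows that the product decomposition in Corollary \ref{cor:product} does not extend to all singular points at which our invariant is infinite.

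\begin{expl}
Let
\[
Y=\{xy+w^2+z^3+tz^2=0\}\subseteq\bA^5,
\]
and let $\pi\colon X\to Y$ be the blowup of the $t$-axis, with exceptional divisor $E$. In the $z$-chart, $X$ is given by $xy+w^2+z+t=0$. This and the analogous computations in the other charts show that $t\colon X\to\bA^1$ is smooth. Since $K_X=\pi^*K_Y+E$, Theorem \ref{thm:monotone} gives $\ta(Y,0;t)=+\infty$. However, the fiber $Y_t$ has an $A_1$ singularity for $t\neq0$ and an $A_2$ singularity for $t=0$.
\end{expl}

\end{document}
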